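\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\overline\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ts}{\widetilde\sigma}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Visibility up to the cloaking threshold]{Visibility up to the cloaking threshold for Calder\'on's inverse problem in the plane}
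\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniqueness in the two-dimensional Calder\'on problem assuming only that the conductivity and its inverse are integrable. The Dirichlet-to-Neumann form determines such a conductivity up to a Sobolev homeomorphism that fixes the boundary, and determines it exactly if it is scalar. Earlier theorems for degenerate conductivities required integrability of exponential type or a derivative. Our hypothesis cannot be relaxed to weak $L^1$ or to any weaker Orlicz condition, so uniqueness persists all the way to the borderline of cloaking. The result also holds for measurements on an arbitrary boundary arc. In particular, the local Dirichlet-to-Neumann map determines a bounded measurable scalar conductivity in a simply connected planar domain.
\end{abstract}

\maketitle

\section{Introduction and main results}

A conductivity that degenerates quickly enough along a closed curve hides everything that the curve encloses. The invisibility cloaks of \cite{GLU} and their planar versions \cite{KSVW} work in this way. In this paper we find how much degeneracy can be allowed in the plane before anything is hidden.

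Calder\'on's problem \cite{C} is to recover the coefficient of
\begin{equation}\label{cond}
\nabla\cdot\sigma\nabla u=0\quad\text{in }\Omega
\end{equation}
from the Dirichlet-to-Neumann map $\Lambda_\sigma:u|_{\p\Omega}\mapsto\nu\cdot\sigma\nabla u|_{\p\Omega}$. For uniformly elliptic scalar conductivities in the plane it was solved by Nachman \cite{N} with two derivatives, by Brown and Uhlmann \cite{BU} with one, and by Astala and P\"aiv\"arinta \cite{AP} with none. A uniformly elliptic anisotropic conductivity is determined up to a change of coordinates \cite{S,ALP05}.

The closest earlier work is that of Astala, Lassas and P\"aiv\"arinta \cite{ALP}. Write $\theta=\tr\sigma+\tr\sigma^{-1}$. They proved uniqueness, up to a change of coordinates, in each of the following classes (Theorems 1.9, 1.8 and 1.11 in the arXiv version):
\begin{itemize}
\item $\sigma$ is scalar and $\exp(\exp(q\theta))\in L^1$ for some $q>0$;
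\item $\exp(p\theta)\in L^1$ for some $p>1$, and $(\det\sigma)^{\pm1/2}$ satisfy a triple exponential integrability condition;
\item $(\det\sigma)^{\pm1}$ are bounded and $\exp(\cA(\theta))\in L^1$, where $\int_1^\infty\cA(t)t^{-2}dt=\infty$ and $t\cA'(t)\to\infty$.
\end{itemize}
They also showed that cloaks made by blowing up a point have $\tr\sigma\notin L^1$, while the standard cloak lies in weak $L^1$. Later, C\^arstea and Wang \cite{CW} treated unbounded conductivities in $W^{1,2}$ under a smallness condition, and Nachman, Regev and Tataru \cite{NRT} gave a reconstruction for scalar $\sigma$ with $\log\sigma\in W^{1,2}$ and boundary value $\sigma=1$. In dimensions $n\geq3$ uniqueness has recently been obtained for $\log\sigma\in W^{1,n}$ \cite{CJLT}, and a counterexample with bounded measurable scalar conductivities has been announced for $n=3$ \cite{O}.

We show that in the plane $\theta\in L^1$ is enough, and that this is optimal. The results are stated in the rest of this section. Section 2 treats the direct problem and the counterexamples. In Section 3 we construct complex geometric optics solutions as limits of those of \cite{AP}. Section 4 contains the main step, and the uniqueness theorems are deduced in Section 5.

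From \cite{AP} we take the $\dbar$ equation in the spectral parameter $k$ and the idea of comparing two conductivities by the argument principle in $k$. In \cite{AP,ALP05,ALP} this comparison rests on the convergence of the phase functions to isothermal coordinates as $k\to\infty$. Under our hypothesis the Beltrami equation for those coordinates need not have a unique normalized solution, and we do not identify the limit. We work instead near one Lebesgue point of $\sigma$, where all phase functions are nearly affine, uniformly in $k$. Rescaling there produces an entire Lipschitz function of a new spectral variable, and Liouville's theorem takes the place of the asymptotics. The argument is in the spirit of the Gleason--Kahane--\.Zelazko characterization of point evaluations; see \cite{MR}.

\subsection{Definition of the measurements}

Let $\Omega\subset\C$ be a bounded simply connected Lipschitz domain. A conductivity is a measurable function on $\Omega$ whose values are symmetric positive definite $2\times2$ matrices. As in \cite{ALP}, the measurements are given by the Dirichlet-to-Neumann form
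\[
Q_\sigma[h]=\inf\{A_\sigma[u]\,;\ u\in W^{1,1}(\Omega),\ u|_{\p\Omega}=h\},\qquad A_\sigma[u]=\int_\Omega\sigma\nabla u\cdot\nabla u,
\]
for real $h\in H^{1/2}(\p\Omega)$. The value $+\infty$ is allowed. For uniformly elliptic $\sigma$ we have $Q_\sigma[h]=\langle\Lambda_\sigma h,h\rangle$. We denote by $\Sigma_1(\Omega)$ the class of conductivities with
\begin{equation}\label{L1}
\int_\Omega(\tr\sigma+\tr\sigma^{-1})<\infty .
\end{equation}
In this class solutions can be discontinuous, and smooth functions need not be dense in the energy norm \cite{Z}. The choice of $W^{1,1}$ is therefore part of the definition.

We call a homeomorphism $F$ \emph{bi-Sobolev} if $F$ and $F^{-1}$ belong to $W^{1,1}_{loc}$, both map null sets to null sets, and the Jacobian $J_F$ is positive a.e. The push-forward of $\sigma$ is
\[
F_*\sigma=\big(J_F^{-1}\,DF\,\sigma\,DF^t\big)\circ F^{-1}.
\]

\subsection{Counterexamples}

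The following elementary shields limit any uniqueness theorem. We write $B(R)=\{|z|<R\}$ and $\D=B(1)$.

\begin{theorem}\label{thm:counter}
Let $\cA:[2,\infty)\to[0,\infty)$ be nondecreasing with $\liminf_{t\to\infty}\cA(t)/t=0$. There are distinct scalar conductivities $\gamma_1,\gamma_2$ in $B(2)$ such that $\cA(\gamma_j+\gamma_j^{-1})\in L^1$ and $Q_{\gamma_1}=Q_{\gamma_2}$. There is also such a pair with $\gamma_j+\gamma_j^{-1}$ in weak $L^1$. In each case one can arrange either that $\gamma_1,\gamma_2\geq1$ or that $\gamma_1,\gamma_2\leq1$.
\end{theorem}

A bi-Sobolev map that relates two scalar conductivities is conformal, so it is the identity if it fixes the boundary. Hence these examples do not come from a change of coordinates, and neither term in \eqref{L1} can be weakened in the scale of Orlicz conditions.

\subsection{Positive results for Calder\'on's inverse problem}

Our main result is the following.

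\begin{theorem}\label{thm:main}
Let $\sigma,\ts\in\Sigma_1(\Omega)$ and $Q_\sigma=Q_{\ts}$. Then there is a homeomorphism $F:\overline\Omega\to\overline\Omega$, bi-Sobolev in $\Omega$ and equal to the identity on $\p\Omega$, such that
\[
\ts=F_*\sigma\quad\text{a.e.}
\]
If $\sigma$ and $\ts$ are scalar, then $\sigma=\ts$ a.e.
\end{theorem}

The three classes of \cite{ALP} listed above, and those of \cite{CW,NRT}, are contained in $\Sigma_1$. Theorems \ref{thm:counter} and \ref{thm:main} put the borderline of uniqueness at $L^1$, where \cite{ALP} found the borderline of cloaking. This is consistent with the electric holograms of \cite{ALP}, some of which belong to $\Sigma_1$. A hologram has the same data as a perfectly insulating disc, but that disc does not belong to $\Sigma_1$. Inside $\Sigma_1$ a hologram is determined like any other conductivity.

Our proof gives no reconstruction algorithm. Also, while bi-Lipschitz maps fixing $\p\Omega$ preserve $Q_\sigma$, we do not determine which bi-Sobolev maps do so.

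\subsection{Measurements on a part of the boundary}

Let $\p\Omega$ be smooth and let $\Gamma\subset\p\Omega$ be a nonempty open arc with $\overline\Gamma\neq\p\Omega$. Prescribing the voltage on $\Gamma$ and insulating the rest of the boundary gives the form
\[
Q_{\sigma,\Gamma}[h]=\inf\{A_\sigma[u]\,;\ u\in W^{1,1}(\Omega),\ u|_\Gamma=h|_\Gamma\},\qquad h\in H^{1/2}(\p\Omega).
\]

\begin{theorem}\label{thm:partial}
Let $\sigma,\ts\in\Sigma_1(\Omega)$ and $Q_{\sigma,\Gamma}=Q_{\ts,\Gamma}$. Then $\ts=F_*\sigma$ for a homeomorphism $F$ of $\Omega\cup\Gamma$ that is bi-Sobolev in $\Omega$ and is the identity on $\Gamma$. If $\sigma$ and $\ts$ are scalar, then $\sigma=\ts$ a.e.
\end{theorem}

\begin{corollary}\label{cor:local}
Let $\sigma,\ts$ be measurable and uniformly elliptic. The conclusions of Theorem \ref{thm:partial} hold if $\Lambda_\sigma h|_\Gamma=\Lambda_{\ts}h|_\Gamma$ for all $h\in C_0^\infty(\Gamma)$. They also hold if the Neumann-to-Dirichlet maps agree on $\Gamma$, modulo constants, for all currents in $C_0^\infty(\Gamma)$ of mean zero.
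\end{corollary}

For smooth conductivities such results are due to Imanuvilov, Uhlmann and Yamamoto \cite{IUY1,IUY2}. For measurable ones, \cite[Thm.~2.3]{ALP05} requires both local maps at once. To our knowledge Corollary \ref{cor:local} is new even for scalar conductivities.

\section{Proofs for the direct problem and for the counterexamples}

\subsection{Approximation by smooth conductivities}

Let $\sigma\in\Sigma_1(\Omega)$. After a dilation we may assume $\overline\Omega\subset B(1/2)$, and we put $\sigma=I$ outside $\Omega$. Set
\[
K_\sigma=\max(\|\sigma\|,\|\sigma^{-1}\|),\qquad \hat\sigma=\sigma/\det\sigma .
\]
The matrix $\hat\sigma$ is $\sigma^{-1}$ conjugated by a rotation through $\pi/2$. By Cauchy--Schwarz, finite energy with respect to $\sigma$ or $\hat\sigma$ implies that the gradient is integrable.

Let $\rho_m\geq0$ be even mollifiers supported in $B(1/(4m))$, and define
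\[
\sigma_m=(\rho_m*\sigma^{-1})^{-1},\qquad K_m=K_{\sigma_m}.
\]
These conductivities are smooth, equal $I$ outside $B(3/4)$, and satisfy $\hat\sigma_m=\rho_m*\hat\sigma$. For positive matrices $M$ the function
\begin{equation}\label{legendre}
M^{-1}\xi\cdot\xi=\sup_X\,(2X\cdot\xi-MX\cdot X)
\end{equation}
is jointly convex in $(M,\xi)$. Jensen's inequality gives, for vector fields $\xi$,
\begin{equation}\label{jensen}
\sigma_m(\rho_m*\xi)\cdot(\rho_m*\xi)\leq\rho_m*(\sigma\xi\cdot\xi).
\end{equation}
Taking $\xi$ constant we find $K_m\leq\rho_m*K_\sigma$. Thus the $K_m$ are locally uniformly integrable, and $\sigma_m^{\pm1}-\sigma^{\pm1}\to0$ a.e.\ and in $L^1(\C)$.

For $B=B(R)$ with $R\geq2$, let $A^B_\sigma$ and $Q^B_\sigma$ be the energy and the form in $B$. As observed in \cite[Sec.~3.1]{ALP}, $Q_\sigma$ determines $Q_\sigma^B$: the number $Q_\sigma^B[h]$ is the infimum of $\int_{B\setminus\overline\Omega}|\nabla u|^2+Q_\sigma[u|_{\p\Omega}]$ over $u\in H^1(B\setminus\overline\Omega)$ with $u|_{\p B}=h$.

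\begin{lemma}\label{lem:DN}
If $u_m\to u$ weakly in $W^{1,1}(B)$, then $A^B_\sigma[u]\leq\liminf A^B_{\sigma_m}[u_m]$. If $h_m\to h$ in $H^{1/2}(\p B)$, then $Q^B_{\sigma_m}[h_m]\to Q^B_\sigma[h]$.
\end{lemma}

\begin{proof}
For a bounded vector field $X$, \eqref{legendre} gives
\[
A^B_{\sigma_m}[u_m]\geq\int_B(2X\cdot\nabla u_m-\sigma_m^{-1}X\cdot X)\longrightarrow\int_B(2X\cdot\nabla u-\sigma^{-1}X\cdot X).
\]
The supremum over $X$ proves the first claim.

Competitors vanishing in $\D$ show that the forms $Q^B_{\sigma_m}$ are uniformly bounded on $H^{1/2}(\p B)$, so we may take $h_m=h$. The minimizers $u_m$ have uniformly integrable gradients, since $|\nabla u_m|^2\leq K_m\,\sigma_m\nabla u_m\cdot\nabla u_m$. By the first claim, $Q^B_\sigma[h]\leq\liminf Q^B_{\sigma_m}[h]$. Conversely, let $u$ be a competitor of finite energy, and take $\chi\in C_0^\infty(B(3/2))$ with $\chi=1$ in $\D$. The functions $\chi(\rho_m*u)+(1-\chi)u$ converge to $u$ in $H^1(B\setminus\overline\D)$, and \eqref{jensen} controls their $\sigma_m$-energy in $\D$. Hence $\limsup Q^B_{\sigma_m}[h]\leq A^B_\sigma[u]$.
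\end{proof}

By polarization, $Q^B_\sigma$ is the form of a bounded operator $\Lambda^B_\sigma$, and
\begin{equation}\label{DNconv}
\Lambda^B_{\sigma_m}h_m\to\Lambda^B_\sigma h\ \text{ weakly in }H^{-1/2}(\p B)\quad\text{if }h_m\to h\text{ in }H^{1/2}(\p B).
\end{equation}

\subsection{The Beltrami equation}

We refer to \cite{AIM} for quasiconformal and quasiregular maps. The distortion of $f$ is $K_f=|Df|^2/J_f$, with the operator norm. Let $\perp$ denote rotation through $\pi/2$. A solution $u$ of \eqref{cond} and its conjugate $v$ are related by
\begin{equation}\label{CR}
\nabla v=(\sigma\nabla u)^\perp .
\end{equation}
For $f=u+iv$ this implies $J_f=\sigma\nabla u\cdot\nabla u=\hat\sigma\nabla v\cdot\nabla v$ and $K_f\leq K_\sigma$.

A $W^{1,1}_{loc}$ map is Lipschitz on each of countably many measurable sets that cover almost every point. Consequently the area formula holds on a set of full measure. The chain rule for approximate derivatives holds a.e.\ whenever the inner map has null preimages of null sets.

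A quasiconformal map $\varphi:\C\to\C$ is \emph{principal} if it is conformal in $|z|>1$ and $\varphi(z)=z+O(1/z)$. The estimate for the inverse in the next lemma is the one used in \cite{HKO,ALP}.

\begin{lemma}\label{lem:principal}
Let $\varphi$ be principal with $K_\varphi\leq K_m$, and let $\psi=\varphi^{-1}$. Then $|\varphi(z)-z|\leq3\min(1,1/|z|)$, and for measurable $E\subset B(R)$
\begin{equation}\label{energy}
\int_E|D\varphi|\leq C_R\Big(\int_EK_m\Big)^{1/2},\qquad\int_{\varphi(E)}|D\psi|^2\leq\int_EK_m .
\end{equation}
There is a nondecreasing $\ell:(0,\infty)\to(0,\infty)$, depending only on $\sigma$, such that
\begin{equation}\label{ell}
|\varphi(z)-\varphi(z')|\geq\ell(|z-z'|),\qquad z\neq z'.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from $\varphi(\overline\D)\subset\overline B(2)$, see \cite[Sec.~2.10]{AIM}, and the Schwarz lemma. Cauchy--Schwarz and a change of variables give \eqref{energy}. Thus $\psi$ has uniformly bounded Dirichlet integral on discs of radius one. As $\psi$ is a homeomorphism, the Courant--Lebesgue lemma gives it a uniform modulus of continuity, which is \eqref{ell}.
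\end{proof}

\begin{lemma}\label{lem:almost}
Let $g_n:\C\to\C$ be quasiconformal maps fixing $0$ and $1$, and suppose that $\int_\C(K_{g_n}-1)(1+|\eta|^2)^{-2}\to0$. Then $g_n$ tends to the identity locally uniformly.
\end{lemma}

\begin{proof}
Use the spherical metric, with area element $dA$, and let $h_n=g_n^{-1}$. Then
\[
\int|Dh_n|^2dA=\int K_{g_n}dA\leq C,\qquad\int|\dbar h_n|^2dA=\int\frac{(K_{g_n}-1)^2}{4K_{g_n}}\,dA\to0 .
\]
The homeomorphisms $h_n$ fix $0,1,\infty$, so they are equicontinuous on the sphere by the Courant--Lebesgue lemma. Every uniform limit is holomorphic, has degree one and fixes three points. Hence $h_n$, and with it $g_n$, tends to the identity uniformly on the sphere.
\end{proof}

\subsection{Proof of Theorem \ref{thm:counter}}

Choose $t_n\geq2^{n+1}$ with $\cA(2t_n)\leq2^{-n}t_n$. Define $\theta:(1,2)\to[1,\infty)$ to be $t_n$ on disjoint intervals of length $1/t_n$ that decrease to $r=1$, and $1$ elsewhere. Then $\int\cA(2\theta)<\infty$ and $\int\theta=\infty$. For the weak $L^1$ example take $\theta(r)=1/(r-1)$. Put $\gamma_j=\theta(|z|)^{\pm1}$ for $1<|z|<2$ and $\gamma_j=j^{\pm1}$ in $\D$.

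With the sign $+$, a function $u$ of finite energy belongs to $H^1(B(2))$. Since $\int\theta=\infty$, the $L^2$ norm of its angular derivative tends to zero along a sequence of circles approaching $\p\D$. So its trace on $\p\D$ is constant. Replacing $u$ by this constant in $\D$ shows that $Q_{\gamma_j}$ does not depend on $j$.

With the sign $-$, both forms are continuous on $H^{1/2}$, so it suffices to consider bounded data and bounded competitors $u$. Choose $1<r_n<r_n'\to1$ with $I_n=\int_{r_n}^{r_n'}\theta\to\infty$. Let $\chi_n(r)$ increase from $0$ to $1$ on $[r_n,r_n']$ with derivative $\theta/I_n$, and be constant on either side. The energy of $\chi_n(|z|)$ is $O(1/I_n)$. Hence $\limsup A_{\gamma_j}[\chi_nu]$ is at most the energy of $u$ in the annulus, and again $Q_{\gamma_1}=Q_{\gamma_2}$. \qed

\section{Complex geometric optics solutions}

\subsection{The solutions for smooth conductivities}

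We use the following known result for $\sigma_m$. The index $m$ is omitted in this subsection, and throughout the paper $|c|=1$.

\begin{proposition}[\cite{AP,ALP05}]\label{prop:AP}
There are continuous functions $a,b$ of $(z,k)\in\C^2$, with $a(z,0)=1$ and $b(z,0)=0$, having the following properties. For $k\neq0$ the function $f_c=ac+b\bar c$ solves \eqref{CR} in $z$, and
\begin{equation}\label{cgo}
f_c(z,k)=c\,e^{ik\varphi_c(z,k)},
\end{equation}
where $\varphi_c(\cdot,k)$ is principal with distortion at most $K_m$. In particular $|b|<|a|$. Moreover,
\begin{equation}\label{dbar}
\dbar_ka=t(k)\,b,\qquad\dbar_k\bar b=t(k)\,\bar a,
\end{equation}
where $t$ is independent of $z$ and $|t(k)|=\lim_{z\to\infty}|zb/a|$.
\end{proposition}

For scalar conductivities this is \cite[Thm.~4.2, Lemma 7.1 and (8.2)]{AP}. In the notation of that paper, $a=(f_\mu+f_{-\mu})/2$, $b=(f_\mu-f_{-\mu})/2$ and $t=-i\tau_\mu$. For general $c$, \eqref{cgo} follows in the same way from Stoilow factorization; see \cite[Lemma 3.2]{ALP}. The anisotropic case is obtained by composing with the isothermal coordinates of \cite[Lemma 3.1]{ALP05}.

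The Schwarz lemma, applied to $b/a$ in $|z|>1$, gives $|t|\leq1$. Let $\delta$ be the continuous logarithm of $a$ with $\delta(z,0)=0$. The limit of $\delta-ikz$ at $z=\infty$ is continuous in $k$ and lies in $2\pi i\mathbb Z$, so it is zero. Therefore, with the principal branch $\Log$,
\begin{equation}\label{phase}
ik\varphi_c=\delta+\Log\Big(1+\frac{b\bar c}{ac}\Big).
\end{equation}
It follows that $\delta$ is the mean of $ik\varphi_c$ over $c$, and that
\begin{equation}\label{Delta}
\Delta:=\log\frac{|a|+|b|}{|a|-|b|}=\max_{c,c'}\re\big(ik(\varphi_c-\varphi_{c'})\big).
\end{equation}
By Lemma \ref{lem:principal} and \eqref{dbar},
\begin{equation}\label{bounds}
|\delta-ikz|\leq3|k|,\qquad\Delta\leq6|k|,\qquad|\dbar_k\delta|\leq1 .
\end{equation}

\subsection{The phase functions near a Lebesgue point}

Let $G$ be the set of common Lebesgue points of $\sigma$ and $\sigma^{-1}$. It has full measure and contains $\C\setminus\overline\Omega$. For $z_0\in G$ and $z_1\neq z_0$ put $S=\sigma(z_0)^{1/2}$ and
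\[
z_\eta=z_0+S\big(\eta\cdot S^{-1}(z_1-z_0)\big),\qquad\eta\in\C,
\]
where the dot is complex multiplication. The values $\eta=0,1$ give back $z_0,z_1$.

\begin{lemma}\label{lem:local}
Given $z_0\in G$, $\e>0$ and $T\geq1$, there are $r>0$ and $C$ with the following property. If $0<|z_1-z_0|<r$ and $m\geq m_0(z_1)$, then for all $k\neq0$ and all $c$ the map $\varphi=\varphi_{m,c}(\cdot,k)$ satisfies
\begin{align}
\big|\varphi(z_\eta)-\varphi(z_0)-\eta(\varphi(z_1)-\varphi(z_0))\big|&\leq\e|\varphi(z_1)-\varphi(z_0)|+C/|k|,&&|\eta|\leq T,\label{affine}\\
|\varphi(z_\eta)-\varphi(z_0)|&\leq\e,&&|\eta|\leq1.\label{equi}
\end{align}
\end{lemma}

\begin{proof}
Let $L:\C\to\C$ be a lift, under the exponential map, of $u+iv\mapsto u+iv/\det S$. The function $L(s)-s$ is smooth and periodic in $\im s$, and independent of $\re s$. So the diffeomorphism $L$ is bi-Lipschitz and at bounded distance from the identity. Put
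\[
g(\eta)=L\big(\log c+ik\varphi(z_\eta)\big).
\]
This is a quasiconformal map of $\C$, and $e^g=u+iv/\det S$, where $u+iv=f_{m,c}$. In the variable $S^{-1}z$ the latter function solves \eqref{CR} with the conductivity $S^{-1}\sigma_mS^{-1}$. Hence
\[
K_g(\eta)-1\leq C\big(\|\sigma_m(z_\eta)-\sigma(z_0)\|+\|\sigma_m^{-1}(z_\eta)-\sigma^{-1}(z_0)\|\big).
\]
Integrate the right side against $(1+|\eta|^2)^{-2}$, and let first $m\to\infty$ and then $z_1\to z_0$. The integral tends to zero because $z_0$ is a Lebesgue point. Lemma \ref{lem:almost} now gives
\[
|g(\eta)-g(0)-\eta(g(1)-g(0))|\leq\e|g(1)-g(0)|,\qquad|\eta|\leq T,
\]
uniformly in $k$ and $c$. Since $L-\mathrm{id}$ is bounded, \eqref{affine} follows.

Apply the last estimate with $\e=1$ and a large $T'$, taking $r$ so small that $|z_{T'}-z_0|\leq1$. For $|\eta|\leq1$, Lemma \ref{lem:principal} yields
\[
|g(\eta)-g(0)|\leq2|g(1)-g(0)|\leq\frac{2|g(T')-g(0)|}{T'-1}\leq\frac{C(z_0)|k|}{T'-1}.
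\]
As $L$ is bi-Lipschitz, this proves \eqref{equi}.
\end{proof}

\subsection{Passage to the limit}

By \eqref{equi} and a diagonal argument on a countable dense subset of $G$, every sequence $\varphi_{m_n,c_n}(\cdot,k_n)$ with $m_n\to\infty$ has a subsequence converging at every point of $G$. Let $\cP$ be the set of all such limits. For the same reason, $\cP$ is equicontinuous at each point of $G$ and sequentially compact under pointwise convergence.

\begin{lemma}\label{lem:P}
Let $\varphi\in\cP$.

(i) $\varphi\in W^{1,1}_{loc}$, and on $G$ it satisfies \eqref{ell} and $|\varphi(z)-z|\leq3\min(1,1/|z|)$.

(ii) There is $\psi\in W^{1,2}_{loc}$, a uniform limit of homeomorphisms of $\C$, with $\psi\circ\varphi=\mathrm{id}$ on $G$. Preimages of connected sets under $\psi$ are connected. Preimages of null sets under $\varphi$ are null, and $J_\varphi\neq0$ a.e.

(iii) If $\varphi$ is the limit of a sequence with $k_n\to\infty$, then $D\varphi\,\sigma^{1/2}$ is complex linear a.e.
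\end{lemma}

\begin{proof}
By Lemma \ref{lem:principal} the approximating maps converge weakly in $W^{1,1}_{loc}$, and a subsequence of their inverses converges uniformly and weakly in $W^{1,2}_{loc}$. This gives (i) and the map $\psi$. A uniform limit of homeomorphisms of the sphere has connected fibres and is closed, so preimages of connected sets are connected. Also $\diam\psi(B)\leq\diam\psi(\p B)$ for every disc $B$. A continuous $W^{1,2}_{loc}$ map with this property takes null sets to null sets \cite{MM}. Hence $\varphi$ has null preimages of null sets, and the area formula gives $J_\varphi\neq0$ a.e.

In case (iii), $\varphi$ satisfies \eqref{affine} without the term $C/|k|$ whenever $z_1,z_\eta\in G$. Divide by $|z_1-z_0|$ and let $z_1\to z_0$, at a point $z_0\in G$ of approximate differentiability. This shows that $D\varphi(z_0)S$ is complex linear.
\end{proof}

For $z$ in a bounded set, \eqref{dbar} and \eqref{bounds} show that $a_m(z,\cdot)$ and $b_m(z,\cdot)$ are bounded in $W^{1,p}_{loc}(\C)$ for all $p<\infty$. Using \eqref{equi} again, we pass to a subsequence of $m$, fixed from now on, along which
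\[
(a_m,b_m)(z,\cdot)\to(a,b)(z,\cdot)\ \text{ locally uniformly for every }z\in G,
\]
and $t_m\to t$ weak$^*$ in $L^\infty$. From now on $a,b,t,\delta,\Delta,f_c,\varphi_c$ denote the limits. They satisfy \eqref{cgo}--\eqref{bounds}, and $\varphi_c(\cdot,k)\in\cP$.

\begin{lemma}\label{lem:subexp}
For each $z\in G$, as $k\to\infty$,
\[
\Delta(z,k)=o(|k|),\qquad\sup_c|ik\varphi_c(z,k)-\delta(z,k)|=o(|k|).
\]
\end{lemma}

\begin{proof}
It suffices to show that $\varphi_{c_n}(z,k_n)-\varphi_1(z,k_n)\to0$ for any $c_n$ and $k_n\to\infty$. We may assume that $k_n/|k_n|\to\alpha$ and that the two sequences of maps converge to $\varphi,\varphi'\in\cP$. By \eqref{phase}, $|\re k_n(\varphi_{c_n}-\varphi_1)|\leq\pi$, so $\re\alpha(\varphi-\varphi')=0$. By Lemma \ref{lem:P}(iii), $D(\varphi-\varphi')\sigma^{1/2}$ is complex linear. Its range lies in a line, so it is zero. Thus $\varphi-\varphi'$ is constant a.e. It vanishes at infinity and is continuous on $G$, hence it vanishes on $G$.
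\end{proof}

\begin{lemma}\label{lem:area}
Fix $k\neq0$ and $c$. Then $f_c=u+iv\in W^{1,1}_{loc}$ solves \eqref{CR}. Moreover:

(i) If $E\subset G$ has full measure, then $\varphi_c(E,k)$ contains almost every point of $\C$.

(ii) For each disc $B$ there are smooth functions $v_j$ such that $v_j\to v$ in $L^1(B)$ and $A^B_{\hat\sigma}[v_j-v]\to0$.
\end{lemma}

\begin{proof}
The functions $f_m=u_m+iv_m=f_{m,c}$ converge to $f=f_c$ weakly in $W^{1,1}_{loc}$, and locally uniformly in $|z|>1$, where they are holomorphic. Equation \eqref{CR} passes to the limit by Egorov's theorem. For $B=B(R)$, $R\geq2$, Lemma \ref{lem:DN} gives
\[
Q^B_\sigma[u|_{\p B}]\leq A^B_\sigma[u]\leq\liminf A^B_{\sigma_m}[u_m]=\lim Q^B_{\sigma_m}[u_m|_{\p B}]=Q^B_\sigma[u|_{\p B}].
\]
Hence $\int_BJ_{f_m}\to\int_BJ_f$. Let $U$ be the interior of the Jordan curve $\varphi_c(\p B)$. Shrink $E$ by a null set so that the area formula holds on it. Since $\varphi_c$ is injective on $G$, we obtain
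\[
\int_{\varphi_c(E\cap B)}|ke^{ik\zeta}|^2=\int_BJ_f=\lim_{m\to\infty}\int_{\varphi_{m,c}(B)}|ke^{ik\zeta}|^2=\int_U|ke^{ik\zeta}|^2 .
\]
As $\varphi_c(E\cap B)\subset\overline U$ and $R$ is arbitrary, (i) follows.

For (ii), let $B'$ be the concentric disc whose radius is larger by one. By Jensen's inequality and $\hat\sigma_m=\rho_m*\hat\sigma$,
\[
A^B_{\hat\sigma}[\rho_m*v_m]\leq A^{B'}_{\hat\sigma_m}[v_m]=\int_{B'}J_{f_m}\leq C .
\]
Since $\rho_m*v_m\to v$ in $L^1(B)$, Mazur's lemma provides suitable convex combinations.
\end{proof}

\subsection{The measurements determine the $\dbar$ equation}

In the rest of the paper $\sigma,\ts\in\Sigma_1(\Omega)$ and $Q_\sigma=Q_{\ts}$. Objects belonging to $\ts$ carry a tilde, and we use one subsequence of $m$ for both conductivities.

\begin{lemma}\label{lem:exterior}
We have $\varphi_c(z,k)=\tilde\varphi_c(z,k)$ for $z\notin\overline\Omega$, and $t=\tilde t$.
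\end{lemma}

\begin{proof}
The function $g=f_c-\tilde f_c$ is holomorphic in the connected set $\C\setminus\overline\Omega$, and $g=e^{ikz}O(1/z)$. If it is not zero there, its winding number on all large circles is negative. Take $B=B(R)$ with $R$ large. By \eqref{DNconv} and $\Lambda^B_\sigma=\Lambda^B_{\ts}$, the tangential derivative of $\im g$ on $\p B$ equals $\Lambda^B_\sigma(\re g)$.

Let $g_m$ solve \eqref{CR} for $\sigma_m$ in $B$, with $\re g_m=\re g$ on $\p B$ and $\int_{\p B}(g_m-g)\,ds=0$. By \eqref{DNconv}, $g_m\to g$ weakly in $H^{1/2}(\p B)$. In $B\setminus\overline\D$ the $g_m$ are holomorphic and bounded in $H^1$. Every weak limit has the same trace as $g$ on $\p B$, so $g_m\to g$ locally uniformly in this annulus. But $g_m$ is quasiregular in $B$, so its winding number on $|z|=R-1$ is nonnegative. Therefore $g=0$. The phases then agree outside $\overline\Omega$, and \eqref{dbar} at an exterior point gives $t=\tilde t$.
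\end{proof}

\section{The $\dbar$ equation in the $k$ plane}

We say that $z\in G$ and $w\in\tilde G$ \emph{meet} if $\varphi_c(z,k)=\tilde\varphi_c(w,k)$ for some $c$ and some $k\neq0$. The main step of the proof is the following.

\begin{theorem}\label{thm:meet}
Each point of $G$ meets at most one point of $\tilde G$.
\end{theorem}

\subsection{Comparison of two solutions}

A \emph{pair} is a couple $x=(a,b)$ of continuous functions of $k$ with $|b|<|a|$, $a(0)=1$ and $b(0)=0$. It has its own $\delta$ and $\Delta$. It is \emph{admissible} if it solves \eqref{dbar} with the coefficient $t=\tilde t$. The pairs at points of $G$ and $\tilde G$ are admissible. By \eqref{bounds}, so is every locally uniform limit, along a subsequence, of $(a_m,b_m)(z_m,\cdot)$ with $z_m$ bounded.

The invertible real linear map $p\mapsto ap+\bar b\bar p$ lifts under the exponential map to the homeomorphism
\[
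N_x(k)(s)=s+\delta(k)+\Log\Big(1+\frac{\overline{b(k)}}{a(k)}\,e^{\bar s-s}\Big),\qquad s\in\C .
\]
For two pairs $x,x'$ put $\omega^s_{x,x'}(k)=N_x(k)^{-1}\big(N_{x'}(k)(s)\big)$. Then $\omega^s_{x,x'}(0)=s$ and
\begin{equation}\label{omega}
|\omega^s_{x,x'}-s-(\delta'-\delta)|\leq\Delta+\Delta'+\pi .
\end{equation}
Part (i) below is Bers' passage to pseudoanalytic functions of the second kind \cite{B}. We count constants as quasiregular.

\begin{lemma}\label{lem:bers}
(i) If $x,x'$ are admissible, then $\omega^s_{x,x'}$ is locally quasiregular in $\C$.

(ii) If $z$ and $w$ meet and $x,x'$ are their pairs, then $\omega^s_{x,x'}$ fails to be injective for some $s$.
\end{lemma}

\begin{proof}
(i) The function $W=a'e^s+\bar b'e^{\bar s}$ solves $\dbar W=t\overline W$. It equals $ap+\bar b\bar p$, where $p=\exp\omega^s_{x,x'}\in W^{1,2}_{loc}$. Differentiating and using \eqref{dbar} gives $a\,\dbar p+\bar b\,\overline{\p p}=0$. On compact sets $|b/a|$ stays away from $1$.

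(ii) At the point $k\neq0$ in question, $(a-a')c+(b-b')\bar c=0$, so $|a-a'|=|b-b'|$. Hence $(a-a')e^s+(\bar b-\bar b')e^{\bar s}=0$ for some $s$, that is, $N_x(k)(s)-N_{x'}(k)(s)\in2\pi i\mathbb Z$. By \eqref{phase}, $|\im(\delta-\delta')|<\pi$. So this difference has modulus less than $2\pi$ and must vanish. Thus $\omega^s_{x,x'}(k)=s=\omega^s_{x,x'}(0)$.
\end{proof}

\subsection{Behaviour for large $k$}

By \eqref{bounds} and the equicontinuity of $\cP$, there is a sequence $R_j\to\infty$ such that
\[
\Phi(z,k)=\lim_{j\to\infty}\frac{\delta(z,R_jk)}{R_j},\qquad\tilde\Phi(w,k)=\lim_{j\to\infty}\frac{\tilde\delta(w,R_jk)}{R_j}
\]
exist for all $z\in G$ and $w\in\tilde G$, locally uniformly in $k$. For $z,w$ in bounded sets, these functions of $k$ are equicontinuous on compact sets. By Lemma \ref{lem:subexp},
\begin{equation}\label{PhiP}
\frac{\Phi(\cdot,k)}{ik}=\lim_{j\to\infty}\varphi_1(\cdot,R_jk)\in\cP,\qquad k\neq0,
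\end{equation}
and likewise for $\tilde\Phi$.

Let $\cC$ be a positively oriented Jordan curve around $0$. We will use the following criterion.
\begin{itemize}
\item[(H)] Let $\omega$ be locally quasiregular in $\C$, and let $g:\cC\to\C\setminus\{0\}$ have winding number one. If $|\omega(R_jk)/R_j-g(k)|\leq\frac34|g(k)|$ on $\cC$ for all large $j$, then $\omega$ is a homeomorphism of $\C$ onto $\C$.
\end{itemize}
Indeed, by the argument principle each value is taken exactly once inside $R_j\cC$ when $j$ is large.

Fix $z_0\in G$. For $z_1\in G\setminus\{z_0\}$ put
\[
\kappa(k)=\delta(z_1,k)-\delta(z_0,k),\qquad\kappa_\infty(k)=\Phi(z_1,k)-\Phi(z_0,k).
\]
With $\ell_1=\ell(|z_1-z_0|)$, Lemmas \ref{lem:P} and \ref{lem:subexp} give
\begin{equation}\label{kappa}
|\kappa(k)|\geq\ell_1|k|-o(|k|),\qquad|\kappa_\infty(k)|\geq\ell_1|k|.
\end{equation}
The function $\kappa_\infty$ has winding number one on every such $\cC$. To see this, note that $\varphi_{m,1}(z,k)-\varphi_{m,1}(z_0,k)$ is continuous and nonzero for $z\neq z_0$, $k\neq0$, and differs from $z-z_0$ by at most $6$. Moving $z$ from $z_1$ towards infinity shows that its winding number in $k$ is zero. By \eqref{ell} this persists in the limits $m\to\infty$ and $j\to\infty$, and the factor $ik$ contributes one.

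The compact set $\{|\kappa_\infty|=1\}$ separates $0$ from $\infty$. So for each $z_1$ we can fix a Jordan curve $\cC$ around $0$ on which $\frac12\leq|\kappa_\infty|\leq2$. To each $w\in\tilde G$ we associate the loop
\[
q_w(k)=\frac{\tilde\Phi(w,k)-\Phi(z_0,k)}{\kappa_\infty(k)},\qquad k\in\cC .
\]

\begin{proposition}\label{prop:key}
If $z_1\in G\setminus\{z_0\}$ is close enough to $z_0$, the following holds for all $w\in\tilde G$ and $\eta_*\in\{0,8\}$. Suppose that $\min|q_w|\leq6$, that $|q_w-\eta_*|\geq1$ on $\cC$, and that $q_w$ has winding number zero about $\eta_*$. Then $\diam q_w(\cC)\leq1$.
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $z_1^n\to z_0$ and $w_n$, with a fixed $\eta_*$. Choose $\e_n\to0$ and $T_n\to\infty$ so slowly that Lemma \ref{lem:local} applies to $z_1^n$ with the parameters $\e_n/4$ and $T_n$. We may assume $\e_n\leq1/8$ and $T_n\geq9$. In Steps 1 and 2, $n$ is fixed and omitted.

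\emph{Step 1. A family of comparison maps.} Let $\tilde x$ be the pair at $w$, and put
\[
x_m(\eta)=(a_m,b_m)(z_\eta,\cdot),\qquad\omega_m(\eta,k)=\omega^0_{x_m(\eta),\tilde x}(k),\qquad\lambda(k)=\tilde\delta(w,k)-\delta(z_0,k).
\]
The function $\omega_m$ is continuous in $\eta$. Apply \eqref{affine}, the convergence at $z_0$ and $z_1$, and Lemma \ref{lem:subexp} at these two points. For each $k$ and all $m\geq m(k)$ we get
\[
|ik\varphi_{m,c}(z_\eta,k)-\delta(z_0,k)-\eta\kappa(k)|\leq\tfrac\e4|\kappa(k)|+o(|k|)
\]
for all $c$ and $|\eta|\leq T$. Here $o(|k|)$ is a locally bounded function of $k$ that does not depend on $m,c,\eta$. Averaging over $c$ gives the same bound for $\delta_m(z_\eta,k)$ in place of $ik\varphi_{m,c}$. By \eqref{Delta}, $\Delta_m(z_\eta,k)$ is at most twice this bound. Also $\tilde\Delta(w,k)=o(|k|)$. Now \eqref{omega} and \eqref{kappa} give a constant $C_0$ such that
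\begin{equation}\label{label}
|\omega_m(\eta,k)-\lambda(k)+\eta\kappa(k)|\leq e(k):=\e|\kappa(k)|+C_0
\end{equation}
for all $k$, $|\eta|\leq T$ and $m\geq m(k)$.

Suppose that $|\eta_m|\leq T$ and that, along a subsequence, $\eta_m\to\eta$ and $x_m(\eta_m)\to x$. We then call $\omega=\omega^0_{x,\tilde x}$ a \emph{comparison map with label} $\eta$. By compactness, every sequence $\eta_m$ has such a subsequence. A comparison map vanishes at $0$, satisfies \eqref{label}, and is locally quasiregular by Lemma \ref{lem:bers}.

\emph{Step 2. A Lipschitz estimate.} If $|\eta-\eta_*|\leq3/4$, then $g=(q_w-\eta)\kappa_\infty$ has winding number one and $|g|\geq|\kappa_\infty|/4$. By \eqref{label} and (H), every comparison map with such a label is a homeomorphism of $\C$. Fix one with label $\eta_*$ and call it $\omega_*$. We claim that for all $k,k'$
\begin{equation}\label{lip}
\tfrac34|\kappa(k)-\kappa(k')|\leq|\omega_*(k)-\omega_*(k')|+2e(k)+2e(k').
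\end{equation}
If this fails, then $d=\kappa(k)-\kappa(k')\neq0$. For large $m$, \eqref{label} shows that the continuous map
\[
\eta\mapsto\eta+\frac{\omega_m(\eta,k)-\omega_m(\eta,k')}{d}
\]
sends the disc $|\eta-\eta_*|\leq3/4$ into itself. By Brouwer's theorem it has a fixed point $\eta_m$. In the limit we obtain a comparison map with label in this disc that takes the same value at $k$ and $k'$. This is impossible, so \eqref{lip} holds.

\emph{Step 3. The rescaled limit is linear.} For each $n$ choose $R=R_j$ so large that $C_0\leq\e_nR$ and
\[
|\kappa(Rk)/R-\kappa_\infty(k)|+|\lambda(Rk)/R-q_w(k)\kappa_\infty(k)|\leq\e_n\quad\text{on }\cC .
\]
Define $\mu_n(y)=R^{-1}\kappa(\omega_*^{-1}(Ry))$ for $y\in\C$. Then $\mu_n(0)=0$, and \eqref{lip} gives
\[
\tfrac34|\mu_n(y)-\mu_n(y')|\leq|y-y'|+2\e_n\big(2+|\mu_n(y)|+|\mu_n(y')|\big).
\]
So a subsequence of $\mu_n$ converges locally uniformly to a Lipschitz map $\mu$ with $\mu(0)=0$.

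Let $\xi\in\C$. For large $n$ take a comparison map $\omega$ with label $\eta_*+\xi$. By \eqref{label},
\[
R^{-1}\omega\big(\omega_*^{-1}(Ry)\big)\longrightarrow y-\xi\mu(y)
\]
locally uniformly as $n\to\infty$. The maps on the left are locally quasiregular, so all their degrees on discs are nonnegative. Hence the limit has nonnegative Jacobian wherever $\mu$ is differentiable. At such a point,
\[
|1-\xi\,\p\mu|\geq|\xi\,\dbar\mu|\quad\text{for all }\xi\in\C .
\]
Taking $\xi=1/\p\mu$, or $\xi$ large if $\p\mu=0$, gives $\dbar\mu=0$. Thus $\mu$ is entire and Lipschitz, and $\mu(y)=\beta y$ for some $\beta\in\C$.

\emph{Step 4. Conclusion.} Put $y_n(k)=\omega_*(Rk)/R$ for $k\in\cC$. Uniformly on $\cC$, as $n\to\infty$,
\begin{equation}\label{end}
y_n=(q_w-\eta_*)\kappa_\infty+o(1),\qquad\mu_n(y_n)=\kappa_\infty+o(1).
\end{equation}
At a point where $|q_w|\leq6$ we have $|y_n|\leq29$ and $|\mu_n(y_n)|\geq\frac12-o(1)$. Hence $\beta\neq0$. Fix $\rho>\max(30,3/|\beta|)$. For large $n$ we have $|\mu_n|>5/2$ on $|y|=\rho$, whereas $|\mu_n|<5/2$ on the connected set $y_n(\cC)$. So $y_n(\cC)\subset B(\rho)$. Now \eqref{end} shows that $q_w\to\eta_*+1/\beta$ uniformly. This contradicts $\diam q_w(\cC)>1$.
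\end{proof}

\subsection{Proof of Theorem \ref{thm:meet}}

Take $z_1$ as in Proposition \ref{prop:key}. Call $w\in\tilde G$ \emph{near} if $\max|q_w|\leq5$. Call it \emph{far} if $\min|q_w|\geq2$ and $q_w$ has winding number zero about $0$. Let $E$ be the set of points that are near or far. We show that $E=\tilde G$.

Suppose that $w\in E$ and $\max|q_w-q_{w'}|\leq1/2$. If $w$ is far and $w'$ is not, then $3/2\leq\min|q_{w'}|<2$, and the proposition with $\eta_*=0$ shows that $w'$ is near. If $w$ is near, the proposition with $\eta_*=8$ gives $\diam q_{w'}(\cC)\leq1$, so $w'$ is near or far. In all cases $w'\in E$.

Let $B$ be a large disc. By equicontinuity in $k$, there are $k_1,\dots,k_N\in\cC$ such that
\[
\max_\cC|q_w-q_{w'}|\leq\max_i|q_w(k_i)-q_{w'}(k_i)|+\tfrac14,\qquad w,w'\in\tilde G\cap B .
\]
By \eqref{PhiP}, the map $w\mapsto(q_w(k_i))_{i=1}^N$ belongs to $W^{1,1}(B)$ and is continuous on $\tilde G\cap B$. It sends $E\cap B$ and $(\tilde G\setminus E)\cap B$ to sets at distance at least $1/4$. So the indicator function of $E$ is a Lipschitz function of this map. It therefore lies in $W^{1,1}(B)$ and is constant a.e. By continuity it is constant on $\tilde G\cap B$. Since $|\tilde\Phi(w,k)-ikw|\leq3|k|$, all points of large modulus are far. Hence $E=\tilde G$.

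Let $w$ be far, and let $x,x'$ be the pairs at $z_0$ and $w$. By \eqref{omega} and Lemma \ref{lem:subexp}, criterion (H) applies to every $\omega^s_{x,x'}$, with $g=q_w\kappa_\infty$. By Lemma \ref{lem:bers}(ii), $w$ does not meet $z_0$.

Suppose finally that two points $w\neq w'$ meet $z_0$. Both are near, so for $k\in\cC$
\[
|k|\,\tilde\ell(|w-w'|)\leq|\tilde\Phi(w,k)-\tilde\Phi(w',k)|\leq10|\kappa_\infty(k)|\leq10|k|\sup_{\varphi\in\cP}|\varphi(z_1)-\varphi(z_0)| .
\]
Divide by $|k|$ and let $z_1\to z_0$ in $G$. The supremum tends to zero, which is a contradiction. \qed

\section{Proofs of the uniqueness results}

\subsection{Construction of the change of coordinates}

Let $\varphi=\varphi_1(\cdot,1)$ and $\tilde\varphi=\tilde\varphi_1(\cdot,1)$, and let $\varphi_m,\tilde\varphi_m$ be their approximations. After passing to a subsequence, the inverses $\psi_m,\tilde\psi_m$ converge uniformly to maps $\psi,\tilde\psi$ as in Lemma \ref{lem:P}. Define
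\[
F=\tilde\psi\circ\varphi\ \text{ on }G,\qquad\tilde F=\psi\circ\tilde\varphi\ \text{ on }\tilde G .
\]
By Lemma \ref{lem:exterior}, both maps are the identity outside $\overline\Omega$.

Let $E\subset\tilde G$ have full measure. Fix a countable dense set of parameters $(k,c)$ containing $(1,1)$. By Lemmas \ref{lem:area}(i) and \ref{lem:P}(ii), for a.e.\ $z$ and each of these parameters there is $w\in E$ with $\varphi_c(z,k)=\tilde\varphi_c(w,k)$. By Theorem \ref{thm:meet}, $w$ does not depend on $(k,c)$, so $w=F(z)$. Thus $F$ has null preimages of null sets. By continuity in the parameters, for a.e.\ $z$
\begin{equation}\label{same}
\tilde\varphi_c(F(z),k)=\varphi_c(z,k)\quad\text{for all }c\text{ and }k\neq0 .
\end{equation}
The same holds with the roles of $\sigma$ and $\ts$ exchanged, and $F,\tilde F$ are inverse to each other a.e.

The maps $F_m=\tilde\psi_m\circ\varphi_m$ converge to $F$ on $G$, and for bounded measurable $E$
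\[
\int_E|DF_m|\leq\Big(\int_{\varphi_m(E)}|D\tilde\psi_m|^2\Big)^{1/2}\Big(\int_EK_m\Big)^{1/2}.
\]
By \eqref{energy} the $DF_m$ are locally uniformly integrable. Hence $F\in W^{1,1}_{loc}$, and likewise $\tilde F\in W^{1,1}_{loc}$.

By \eqref{same} and \eqref{PhiP}, $\tilde\Phi(F(z),1)=\Phi(z,1)$ a.e. The chain rule and Lemma \ref{lem:P}(ii),(iii) show that $(\ts\circ F)^{-1/2}DF\,\sigma^{1/2}$ is invertible and complex linear a.e. So $J_F>0$, and $F_*\sigma$ is a scalar multiple of $\ts$ at a.e.\ point. Write $\tilde f_1(\cdot,1)=\tilde u+i\tilde v$. Since $f_1=\tilde f_1\circ F$, the chain rule and \eqref{CR} give
\[
(F_*\sigma\,\nabla\tilde u)^\perp=\nabla\tilde v=(\ts\nabla\tilde u)^\perp .
\]
As $J_{\tilde\varphi}\neq0$ a.e., we have $\nabla\tilde u\neq0$ a.e. Therefore
\begin{equation}\label{push}
F_*\sigma=\ts,\quad\text{and consequently}\quad F_*\hat\sigma=\ts/\det\ts .
\end{equation}

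\subsection{The change of coordinates is a homeomorphism}

The maps $\varphi$ and $\tilde\varphi$ may be discontinuous. We show that their discontinuities cancel.

\begin{lemma}\label{lem:fibres}
The maps $\psi$ and $\tilde\psi$ have the same fibres.
\end{lemma}

\begin{proof}
By symmetry it suffices to show that $\tilde\psi$ is constant on each continuum $Y=\psi^{-1}(p)$. Suppose that it is not. Then there are parallel lines $L_\tau$, with $\tau$ in an interval, such that $\tilde\psi(Y)$ has points on both sides of each. Choose $\rho>2$ with $\tilde\psi(Y)\subset B(\rho)$, and let $k=1/(2\rho+6)$. Put
\[
V=(\im f_1,\im f_i)(\cdot,k),\qquad\tilde V=(\im\tilde f_1,\im\tilde f_i)(\cdot,k).
\]
For distinct $w,w'\in\tilde G\cap B(\rho)$ we have $k|\tilde\varphi_c(w,k)-\tilde\varphi_c(w',k)|\leq1$. By \eqref{cgo} and \eqref{ell}, $|\tilde f_c(w,k)-\tilde f_c(w',k)|\geq c_0\tilde\ell(|w-w'|)$ for all $c$, with a constant $c_0>0$. This bounds from below the least singular value of the real linear map $c\mapsto\tilde f_c(w,k)-\tilde f_c(w',k)$, and hence the norm of its second row. That is,
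\begin{equation}\label{separate}
|\tilde V(w)-\tilde V(w')|\geq c_0\tilde\ell(|w-w'|).
\end{equation}

Let $V_j$ be smooth approximations of $V$ in $B(\rho+7)$, as in Lemma \ref{lem:area}(ii). We have $V_j\circ\tilde F\in W^{1,1}_{loc}$ and $V\circ\tilde F=\tilde V$. By \eqref{push} and the area formula, the energy of $V_j\circ\tilde F-\tilde V$ in $B(\rho)$ with respect to $\ts/\det\ts$ tends to zero. Since $\tilde F$ is the identity outside $\D$, it follows that $V_j\circ\tilde F\to\tilde V$ in $W^{1,1}(B(\rho))$. After passing to a subsequence, for a.e.\ $\tau$ the following hold:
\begin{itemize}
\item almost every point of $L_\tau$ lies in $\tilde G$;
\item $\tilde\varphi$ and $\tilde V$ agree a.e.\ on $L_\tau$ with continuous functions $\tilde\varphi_\tau$ and $\tilde V_\tau$;
\item $V_j\circ\psi\circ\tilde\varphi_\tau\to\tilde V_\tau$ uniformly on $L_\tau\cap B(\rho)$.
\end{itemize}

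Since $\tilde\psi\circ\tilde\varphi_\tau=\mathrm{id}$ and $|\tilde\varphi_\tau(w)-w|\leq3$, the set $\tilde\varphi_\tau(L_\tau)$ is a Jordan curve through $\infty$. It separates the points far to one side of $L_\tau$ from those far to the other side. The preimages under $\tilde\psi$ of the two open half-planes bounded by $L_\tau$ are connected and avoid this curve, so they lie on opposite sides of it. The continuum $Y$ intersects both preimages. Hence $\tilde\varphi_\tau(w_\tau)\in Y$ for some $w_\tau\in L_\tau$. Then $w_\tau\in\tilde\psi(Y)\subset B(\rho)$ and
\[
\tilde V_\tau(w_\tau)=\lim_{j\to\infty}V_j(p).
\]
The right side does not depend on $\tau$. Take two such lines, and approximate the points $w_\tau$ along them by points of $\tilde G$ where $\tilde V=\tilde V_\tau$. This contradicts \eqref{separate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The maps $\psi,\tilde\psi$ are proper continuous surjections with the same fibres. So there is a homeomorphism $F'$ of $\C$ with $F'\circ\psi=\tilde\psi$. Composing with $\varphi$ and $\tilde\varphi$ shows that $F'=F$ on $G$ and $(F')^{-1}=\tilde F$ on $\tilde G$. Thus $F'$ is bi-Sobolev, is the identity on $\C\setminus\Omega$, and satisfies \eqref{push}.

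If both conductivities are scalar, \eqref{push} gives $\dbar F'=0$ a.e. By Weyl's lemma $F'$ is entire, so it is the identity.
\end{proof}

\subsection{Measurements on an arc}

The use of a change of coordinates to reach other geometries goes back to \cite{ALP05}. Since Theorem \ref{thm:main} allows degeneracy up to the boundary, we can collapse the inaccessible arc to a point.

\begin{proof}[Proof of Theorem \ref{thm:partial}]
Map $\overline\Omega$ to the square $[0,1]^2$ by an orientation preserving bi-Lipschitz map that takes $\p\Omega\setminus\Gamma$ to the side $x=0$. Compose it with $(x,y)\mapsto(x,xy)$. The result is a Lipschitz map $\Theta$ of $\overline\Omega$ onto the closure of the triangle $\Omega'=\{0<y<x<1\}$. It is a locally bi-Lipschitz homeomorphism from $\Omega\cup\Gamma$ to $\overline{\Omega'}\setminus\{0\}$. We have
\[
\int_{\Omega'}\big(\tr\Theta_*\sigma+\tr(\Theta_*\sigma)^{-1}\big)=\int_\Omega\tr\big(D\Theta\,(\sigma+\hat\sigma)\,D\Theta^t\big)<\infty,
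\]
so $\Theta_*\sigma\in\Sigma_1(\Omega')$.

Composition with $\Theta$ preserves the energy. In both domains finite energy implies that the gradient is integrable. Hence the $W^{1,1}$ functions of finite energy correspond to each other, and so do their traces on $\Gamma$ and $\p\Omega'\setminus\{0\}$. On $\Gamma$ the map $\Theta$ is bi-Lipschitz with respect to arc length. So for $h\in H^{1/2}(\p\Omega')$ the function $h\circ\Theta|_\Gamma$ extends to some $h_1\in H^{1/2}(\p\Omega)$, and
\[
Q_{\Theta_*\sigma}[h]=Q_{\sigma,\Gamma}[h_1]=Q_{\ts,\Gamma}[h_1]=Q_{\Theta_*\ts}[h].
\]
Let $F'$ be given by Theorem \ref{thm:main} in $\Omega'$. Then $F=\Theta^{-1}\circ F'\circ\Theta$ is the required map. In the scalar case $F$ is holomorphic in $\Omega$ and equals the identity on $\Gamma$, so it is the identity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
Let $\mathcal N_\sigma$ be the Neumann-to-Dirichlet map. For $g\in C_0^\infty(\Gamma)$ of mean zero,
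\[
\langle g,\mathcal N_\sigma g\rangle=\sup_{u\in H^1(\Omega)}\big(2\langle g,u\rangle-A_\sigma[u]\big)=\sup_h\big(2\langle g,h\rangle-Q_{\sigma,\Gamma}[h]\big).
\]
The form $Q_{\sigma,\Gamma}$ is the square of an equivalent Hilbert norm on $H^{1/2}(\Gamma)/\mathbb R$, and these $g$ are dense in the dual space. So the local Neumann-to-Dirichlet map determines $Q_{\sigma,\Gamma}$, and Theorem \ref{thm:partial} applies.

Each such $g$ is the tangential derivative of some $h\in C_0^\infty(\Gamma)$. If $u$ solves \eqref{cond} with boundary value $h$, then its conjugate $v$ solves the Neumann problem for $\hat\sigma$ with current $-g$. Hence
\[
\langle\Lambda_\sigma h,h\rangle=A_\sigma[u]=A_{\hat\sigma}[v]=\langle g,\mathcal N_{\hat\sigma}g\rangle .
\]
Thus the local Dirichlet-to-Neumann map of $\sigma$ determines $Q_{\hat\sigma,\Gamma}$. Apply Theorem \ref{thm:partial} to $\sigma/\det\sigma$ and $\ts/\det\ts$, and note that the involution $\sigma\mapsto\sigma/\det\sigma$ commutes with $F_*$.
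\end{proof}

\end{document}
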